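# The moduli space of curves of genus nine is rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space $\mathcal M_9$ of curves of genus nine is rational. We also prove that the moduli spaces $\mathcal S_g^-$ of odd spin curves are rational for $5\le g\le 8$.

## 1. Introduction

Takagi and Zucconi [TZ2] proved that the moduli space of one-pointed ineffective spin hyperelliptic curves is rational, by realizing it as a quotient attached to an almost del Pezzo threefold. Behind their work lies a classical question: for which $g$ are the full moduli spaces $\mathcal M_g$ of curves and $\mathcal S_g^\pm$ of spin curves rational? To our knowledge, the best previous results are the following.

* $\mathcal M_g$ is rational for $g\le 6$. This is due to Igusa [Ig] for $g=2$, Shepherd-Barron [SB1, SB2] for $g=4,6$, and Katsylo [Ka1, Ka2] for $g=5,3$. It is unirational for $g\le 14$, by work of Severi, Sernesi, Chang–Ran and Verra; see [Ve]. No $\mathcal M_g$ with $g\ge7$ was known to be rational.
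* $\mathcal S_g^\pm$ is rational for $g\le4$. In genus four this is due to Takagi–Zucconi [TZ1] in the even case and Pernigotti–Verra [PV] in the odd case. Farkas and Verra proved that $\mathcal S_g^-$ is unirational for $g\le8$ [FV1] and for $g=9$ [FV2].

We work over $\mathbb C$ and prove two new results.

**Theorem A.** *The moduli space $\mathcal M_9$ is rational. It is even rational over $\mathbb Q$.*

**Theorem B.** *The moduli space $\mathcal S_g^-$ is rational for $g=5,6,7,8$.*

We do not settle the rationality of $\mathcal M_7$, $\mathcal M_8$ or $\mathcal S_9^-$.

By a theorem of Mukai, $\mathcal M_9$ is birational to $\mathrm{Gr}(5,V)/\mathrm{Sp}_6$, where $V$ has dimension $14$. The representation $V$ is itself symplectic. Since $5$ is odd, a general $5$-plane in $V$ contains a distinguished line, namely its radical. This reduces the group from $\mathrm{Sp}_6$ to $\mathrm{SL}_3\rtimes\mathbb Z/2$ and leads to a birational equivalence
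$$\mathcal M_9\sim \mathbb P^8/(\mathfrak S_4\wr\mathbb Z/2)\times\mathbb A^{16}.$$
The use of a kernel to produce a slice is in the spirit of Bogomolov and Katsylo [BK].

For Theorem B we follow Farkas and Verra [FV1] in fibring $\mathcal S_g^-$ over a space of non-reduced hyperplane sections, which they call clusters. The new step is to identify this space with the space of skew-symmetric matrices modulo monomial transformations. This is a non-reduced analogue of Coble's description of self-associated point sets [EP]. For reduced zero-dimensional sections of Mukai varieties, see [Pe, BeK, SA].

Theorem A is proved in Section 3, and Theorem B in Sections 4–7.

## 2. Known tools

### Rational quotients

Let a linear algebraic group $G$ act on an irreducible variety $X$. We write $X/G$ for a model of the field $\mathbb C(X)^G$, and $\sim$ for birational equivalence. By Rosenlicht's theorem, $X/G$ parametrizes the orbits in a dense invariant open subset. We freely pass to such subsets. The action is *generically free* if a general point has trivial stabilizer. Projective spaces and Grassmannians parametrize subspaces.

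We use two standard facts; see [BK, Bö, CGR].

**Slice lemma.** *Let $X\to Y$ be a dominant equivariant morphism. Suppose that $y\in Y$ has dense orbit and stabilizer $H$, and that the fibre $X_y$ is irreducible. Then $X/G\sim X_y/H$.*

**No-name lemma.** *Suppose that $G$ acts generically freely on $X$, and let $\mathcal E$ be a $G$-linearized vector bundle of rank $r$. Then $\mathcal E$ has a basis of invariant sections over a dense invariant open set. In particular,*
$$\mathcal E/G\sim X/G\times\mathbb A^r,\qquad \mathrm{Gr}_X(k,\mathcal E)/G\sim X/G\times\mathbb A^{k(r-k)}.$$

The first formula also holds for an equivariant affine bundle, since such a bundle is open in the projectivization of a linearized vector bundle.

**Lemma 1.** *Let $R,R'$ be representations of a finite group $F$. Suppose that $F$ acts faithfully on $\mathbb P(R)$ and on $R'$, and that $R'/F$ is rational. Then $\mathbb P(R)/F\times\mathbb A^m$ is rational for every $m\ge\dim R'$.*

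*Proof.* Apply the no-name lemma to the two projections of $\mathbb P(R)\times R'$. This gives $\mathbb P(R)/F\times\mathbb A^{\dim R'}\sim R'/F\times\mathbb P(R)$. ∎

### Mukai's models

Consider the following homogeneous varieties $\Sigma\subset\mathbb P(V)$.

| $g$ | $G$ | $V$ | $\dim V$ | $\Sigma$ |
|---|---|---|---|---|
| 6 | $\mathrm{SL}_5$ | $\Lambda^2\mathbb C^5$ | 10 | $\mathrm{Gr}(2,5)$ |
| 7 | $\mathrm{Spin}_{10}$ | half-spin | 16 | spinor tenfold |
| 8 | $\mathrm{SL}_6$ | $\Lambda^2\mathbb C^6$ | 15 | $\mathrm{Gr}(2,6)$ |
| 9 | $\mathrm{Sp}_6$ | $\ker(\Lambda^3\mathbb C^6\to\mathbb C^6)$ | 14 | $\mathrm{LG}(3,6)$ |

For a subspace $W\subset V$, put $\Sigma_W=\Sigma\cap\mathbb P(W)$. For $g=7,8,9$, let $\mathcal H_g\subset\mathrm{Gr}(g,V)$ be the open set where $\Sigma_W$ is a smooth curve. For $g=6$, let $\mathcal H_6$ parametrize the smooth quadric sections of smooth surfaces $\Sigma_W$ with $\dim W=6$. In all cases these are canonical curves of genus $g$ in $\mathbb P(W)$, and $\dim\mathcal H_g=3g-3+\dim G$.

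**Mukai's theorem** ([Mu1, Mu2, Mu3]; see also [SB2] for $g=6$ and [FV1, §3]). *For $6\le g\le9$, the classifying map induces a birational equivalence $\mathcal H_g/G\sim\mathcal M_g$.*

## 3. Proof of Theorem A

Let $E=E_+\oplus E_-$, where $E_+=\langle e_1,e_2,e_3\rangle$ and $E_-=\langle f_1,f_2,f_3\rangle$. Give $E$ the symplectic form for which $E_\pm$ are isotropic and $\omega(e_i,f_j)=\delta_{ij}$. Let $V\subset\Lambda^3E$ be the kernel of contraction with $\omega$.

Put $e=e_1\wedge e_2\wedge e_3$ and $\hat e_j=e_{j+1}\wedge e_{j+2}$, with indices modulo $3$. Define $f$ and $\hat f_j$ in the same way. Then
$$V=\mathbb Ce\oplus Q_+\oplus Q_-\oplus\mathbb Cf,$$
where
$$Q_+=\Big\{\sum x_{ij}\,e_i\wedge\hat f_j : x=x^t\Big\},\qquad Q_-=\Big\{\sum y_{ij}\,f_i\wedge\hat e_j : y=y^t\Big\}.$$
We identify each of $Q_\pm$ with the space of symmetric $3\times3$ matrices.

The wedge product defines an $\mathrm{Sp}_6$-invariant skew form $\Omega$ on $V$. It pairs $\mathbb Ce$ perfectly with $\mathbb Cf$ and $Q_+$ perfectly with $Q_-$, and all other pairings of summands vanish. Thus $\Omega$ is symplectic. Taking orthogonal complements in Mukai's theorem gives
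$$\mathcal M_9\sim\mathrm{Gr}(5,V)/\mathrm{Sp}_6.\tag{1}$$

Embed $\mathrm{GL}_3$ in $\mathrm{Sp}_6$ by letting $h$ act as $h$ on $E_+$ and as $h^{-t}=(h^t)^{-1}$ on $E_-$. Let $\tau$ be the involution of $E$ that exchanges $e_i$ and $f_i$. It changes the sign of $\omega$, so it preserves $V$, and $\sqrt{-1}\,\tau\in\mathrm{Sp}_6$. The group $H=\mathrm{SL}_3\rtimes\langle\tau\rangle$ acts on $Q=Q_+\oplus Q_-$ by
$$h(x,y)=(hxh^t,\;h^{-t}yh^{-1}),\qquad\tau(x,y)=(y,x).$$

### Step 1. Reduction to $H$

Put $v=e+f$.

*The orbit of $[v]$ is dense in $\mathbb P(V)$.* For a symmetric matrix $x$, the endomorphism $f_j\mapsto\sum_i x_{ij}e_i$, $e_j\mapsto0$ lies in $\mathfrak{sp}_6$. It sends $v$ to the element $x$ of $Q_+$. Hence $Q_+\subset\mathfrak{sp}_6v$, and likewise $Q_-\subset\mathfrak{sp}_6v$. The identity of $\mathfrak{gl}_3$ sends $v$ to $3(e-f)$. Therefore $\mathfrak{sp}_6v+\mathbb Cv=V$.

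*The stabilizer of $[v]$ has the same image in $\mathrm{PGL}(V)$ as $H$.* For $u=u_++u_-\in E$ we have
$$u\wedge v=u_-\wedge e+u_+\wedge f.$$
If both $u_\pm$ are nonzero, the two terms represent $4$-planes meeting in dimension $2$, so their sum is not decomposable. Thus $u\wedge v$ is decomposable exactly when $u\in E_+\cup E_-$. The stabilizer of $[v]$ therefore permutes $E_+$ and $E_-$.

The element $\sqrt{-1}\,\tau$ fixes $[v]$ and exchanges these two spaces. An element preserving both is some $h\in\mathrm{GL}_3$. It fixes $[v]$ exactly when $\det h=(\det h)^{-1}$, that is, when $h\in\pm\mathrm{SL}_3$. This proves the claim.

Let $X\subset\mathrm{Gr}(5,V)$ be the dense open set where $\Omega|_U$ has rank $4$. Define
$$\kappa:X\to\mathbb P(V),\qquad U\mapsto U\cap U^\perp .$$
This morphism is equivariant for the whole group $\mathrm{Sp}(V,\Omega)$, so it is surjective. Its fibre over $[v]$ is the open set of nondegenerate $4$-planes in $v^\perp/\mathbb Cv=Q$. By (1) and the slice lemma,
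$$\mathcal M_9\sim\mathrm{Gr}(4,Q_+\oplus Q_-)/H.\tag{2}$$

### Step 2. Dividing by the centre of $\mathrm{SL}_3$

Put
$$Y=\mathrm{Gr}(4,Q_+)\times\mathrm{Gr}(4,Q_-),\qquad\Gamma=H/\mu_3=\mathrm{PGL}_3\rtimes\langle\tau\rangle .$$
The group $\Gamma$ acts on $Y$. Let $\mathcal A,\mathcal B$ be the two tautological bundles on $Y$. The rank $8$ bundle
$$\mathcal E=\Lambda^3\mathcal A\oplus\Lambda^3\mathcal B$$
is $H$-linearized, with $\tau$ exchanging the summands. The subgroup $\mu_3$ acts trivially on it, so it is $\Gamma$-linearized.

A general $4$-plane $L\subset Q_+\oplus Q_-$ projects isomorphically onto $4$-planes $A\subset Q_+$ and $B\subset Q_-$. Send $L$ to the image of $\Lambda^3L\to\Lambda^3A\oplus\Lambda^3B$. This defines an $H$-equivariant rational map
$$\mathrm{Gr}(4,Q)\dashrightarrow\mathrm{Gr}_Y(4,\mathcal E).\tag{3}$$

Over a fixed $(A,B)$, the plane $L$ is the graph of an arbitrary isomorphism $\varphi:A\to B$, and its image is the graph of $\Lambda^3\varphi$. The homomorphism $\Lambda^3:\mathrm{GL}_4\to\mathrm{GL}_4$ is surjective with kernel $\mu_3$. Moreover, $\zeta\in\mu_3\subset\mathrm{SL}_3$ acts by $\varphi\mapsto\zeta^{-4}\varphi=\zeta^{-1}\varphi$. Hence (3) is dominant and its general fibres are exactly the $\mu_3$-orbits. Together with (2), this gives
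$$\mathcal M_9\sim\mathrm{Gr}_Y(4,\mathcal E)/\Gamma.\tag{4}$$

### Step 3. The action on $Y$

Let $A_0$ be the $4$-dimensional space of symmetric matrices with $x_{11}=x_{22}=x_{33}$. Up to scalars, its rank-one elements are the four matrices $pp^t$ with $p=(1,\pm1,\pm1)^t$, and these span $A_0$. The stabilizer of $A_0$ in $\mathrm{PGL}_3$ is therefore the group $O\cong\mathfrak S_4$ that permutes these four points of $\mathbb P^2$. We represent $O$ by the signed permutation matrices of determinant $1$.

Since $\dim\mathrm{PGL}_3=8=\dim\mathrm{Gr}(4,6)$, the orbit of $A_0$ is dense. Thus $(a,b)\mapsto(aA_0a^t,\,bA_0b^t)$ identifies $\mathrm{PGL}_3/O\times\mathrm{PGL}_3/O$ with a dense open subset of $Y$. The action of $\Gamma$ lifts to $\mathrm{PGL}_3\times\mathrm{PGL}_3$ as
$$h(a,b)=(ha,\,h^{-t}b),\qquad\tau(a,b)=(b,a).$$

The $\mathrm{PGL}_3$-orbits of pairs $(a,b)$ are classified by $m=b^ta\in\mathrm{PGL}_3$. Replacing $(a,b)$ by $(ao_1,bo_2)$ with $o_i\in O$ replaces $m$ by $o_2^tmo_1$. The involution $\tau$ replaces $m$ by $m^t$. These operations define a linear action of
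$$F=(O\times O)\rtimes\mathbb Z/2=\mathfrak S_4\wr\mathbb Z/2$$
on the space $\mathrm{Mat}_3$ of $3\times3$ matrices, and
$$Y/\Gamma\sim\mathbb P(\mathrm{Mat}_3)/F.\tag{5}$$

The group $F$ acts faithfully on $\mathbb P(\mathrm{Mat}_3)$, because it acts faithfully on the rank-one locus $\mathbb P^2\times\mathbb P^2$. So a general $m$ has trivial stabilizer in $F$.

Suppose that $\gamma\in\Gamma$ fixes a general point $(aO,bO)$, say $\gamma(a,b)=(ao_1,bo_2)$. Then $o_2^tmo_1$ equals $m$ if $\gamma\in\mathrm{PGL}_3$, and equals $m^t$ otherwise. Since $m$ has trivial stabilizer, we get $\gamma\in\mathrm{PGL}_3$ and $o_1=o_2=1$. Hence $\gamma=1$. Thus **$\Gamma$ acts generically freely on $Y$**.

### Step 4. Conclusion

By (4), (5) and the no-name lemma,
$$\mathcal M_9\sim\mathbb P(\mathrm{Mat}_3)/F\times\mathbb A^{16}.$$
The group $F$ has a faithful permutation representation on $\mathbb C^4\oplus\mathbb C^4$. Using elementary symmetric functions on each summand, we find
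$$(\mathbb C^4\oplus\mathbb C^4)/F\cong\mathrm{Sym}^2(\mathbb A^4)\cong\mathbb A^4\times(\mathbb A^4/\pm1),$$
which is rational. Since $16\ge8$, Lemma 1 shows that $\mathcal M_9$ is rational.

Finally, $\Sigma$, $\Omega$, $v$, $A_0$, the groups $H,\Gamma,F$ and their actions are all defined over $\mathbb Q$. So are the maps giving (2), (4) and (5). They are birational over $\mathbb Q$ because they are birational over $\mathbb C$. The no-name lemma and the last quotient computation hold over $\mathbb Q$ as well. Hence $\mathcal M_9$ is rational over $\mathbb Q$. ∎

## 4. Odd theta characteristics and skew matrices

From now on $5\le g\le8$ and $n=g-1$. A *cluster* in $\mathbb P^{n-1}$ is a union of $n$ subschemes of length two, supported at $n$ linearly independent points.

The variety $\mathcal S_g^-$ is irreducible. For a general $(C,\theta)\in\mathcal S_g^-$, one has $h^0(\theta)=1$ and the divisor $D\in|\theta|$ is reduced; see [FV1]. Then $2D$ is a hyperplane section of the canonical curve. It is a cluster in that hyperplane, because $h^0(K_C-D)=1$. Conversely, a hyperplane section that is a cluster has the form $2D$, where $\mathcal O(D)$ is a theta characteristic with $h^0=1$.

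Let $P\subset\mathbb P(\Lambda^2\mathbb C^n)$ be the open set of skew matrices $a=(a_{ij})$ with no zero row. Let $e_1,\dots,e_n$ now denote the standard basis of $\mathbb C^n$, and put $a_i=\sum_ja_{ij}e_j$. Let $Z_a\subset\mathbb P^{n-1}$ be the cluster supported at the points $[e_i]$, with tangent line $\langle e_i,a_i\rangle$ at $[e_i]$.

Let $N\subset\mathrm{GL}_n$ be the group of monomial matrices. It acts on $P$ by $a\mapsto\nu a\nu^t$, and $\nu(Z_a)=Z_{\nu a\nu^t}$.

**Lemma 2.**

1. *A cluster that is a hyperplane section of a smooth canonical curve is projectively equivalent to some $Z_a$.*
2. *Suppose that all off-diagonal entries of $a$ are nonzero. If $\nu\in\mathrm{GL}_n$ and $\nu(Z_a)=Z_b$, then $\nu\in N$ and $[b]=[\nu a\nu^t]$.*

*Proof.* (1) Let $\eta$ be a differential with divisor $2(p_1+\dots+p_n)$. Choose local coordinates $z_i$ at $p_i$ with $\eta=z_i^2dz_i$. Since the $p_i$ are independent, there are holomorphic differentials $\alpha_1,\dots,\alpha_n$ with expansions
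$$\alpha_j=(\delta_{ij}+a_{ij}z_i+\cdots)\,dz_i\quad\text{at }p_i .$$
The residue theorem for $\alpha_j\alpha_k/\eta$ gives $a_{jk}+a_{kj}=0$. No row of $a$ vanishes, because the canonical map is an embedding. In the coordinates $\alpha_1,\dots,\alpha_n$ on the hyperplane $\eta=0$, the cluster is $Z_a$.

(2) The map $\nu$ permutes the coordinate points, so $\nu\in N$. We may therefore assume $\nu=1$. Then $b_i=\lambda_ia_i$ for some scalars $\lambda_i$, and skew-symmetry forces $\lambda_i=\lambda_j$ for all $i,j$. ∎

**Lemma 3.** *Let $n\ge5$.*

1. *The group $N/\mathbb G_m$ acts generically freely on $P$.*
2. *Let $\mathcal T$ be an $N$-linearized vector bundle of rank $r\ge n$ on a dense invariant open subset of $P$. If the scalars in $N$ act on $\mathcal T$ with weight one, then $\mathbb P(\mathcal T)/N$ is rational.*

*Proof.* (1) If $\mathrm{diag}(s_i)$ fixes a general $[a]$, then $s_is_j$ is independent of the pair $i\ne j$. So $\mathrm{diag}(s_i)$ is scalar.

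It remains to check that $\mathfrak S_n$ acts faithfully on the field of torus-invariant rational functions on $P$. The $3$-cycle $(2\,3\,4)$ moves the invariant $a_{12}a_{34}/(a_{13}a_{24})$. The kernel is thus a normal subgroup not containing the alternating group. It is trivial since $n\ge5$.

(2) The bundle $\mathcal Hom(\mathcal T,\mathbb C^n)$ is linearized for $N/\mathbb G_m$. By (1) and the no-name lemma, it generically has a basis of invariant sections. A general linear combination of these is, after shrinking $P$, an equivariant surjection $\mathcal T\to P\times\mathbb C^n$. This makes $\mathcal T$ an affine bundle over $P\times\mathbb C^n$, on which $N$ acts generically freely.

The vector $(1,\dots,1)$ has dense $N$-orbit in $\mathbb C^n$ and stabilizer $\mathfrak S_n$. The no-name and slice lemmas give
$$\mathbb P(\mathcal T)/N\sim\mathcal T/N\sim(P\times\mathbb C^n)/N\times\mathbb A^{r-n}\sim\mathbb P(\Lambda^2\mathbb C^n)/\mathfrak S_n\times\mathbb A^{r-n}.$$
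Let $R$ be the standard $(n-1)$-dimensional representation of $\mathfrak S_n$. Then $\Lambda^2\mathbb C^n=R\oplus\Lambda^2R$, so $\mathbb P(\Lambda^2\mathbb C^n)$ is birational to a linearized vector bundle over $\mathbb P(R)$. The action on $\mathbb P(R)$ is faithful, and its quotient is the weighted projective space $\mathbb P(2,\dots,n)$. The no-name lemma finishes the proof. ∎

## 5. A linear section determines its embedding

Let $g\in\{6,7,8\}$. Let $\widetilde G\subset\mathrm{GL}(V)$ be the group generated by the scalars and the image of $G$.

**Proposition 4.** *Let $U,U'\subset V$ be subspaces such that $\Sigma_U$ and $\Sigma_{U'}$ are nonempty and of the expected dimension. Let $\phi:U\to U'$ be a linear isomorphism carrying the scheme $\Sigma_U$ onto $\Sigma_{U'}$. Then $\phi$ is the restriction of a unique element of $\widetilde G$.*

*Proof.* Let $S=\mathrm{Sym}\,V^*$, and let $A$ be the homogeneous coordinate ring of $\Sigma$. Consider the bigraded algebra $T=\mathrm{Tor}^S(A,\mathbb C)$ and its components
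$$T_1=\mathrm{Tor}^S_1(A,\mathbb C)_2,\qquad T_2=\mathrm{Tor}^S_2(A,\mathbb C)_3,\qquad T_3=\mathrm{Tor}^S_3(A,\mathbb C)_5 .$$
The known minimal resolutions of $A$ ([We, §6.4], [Ku]) give the following $G$-modules.

| $g$ | $T_1$ | $T_2$ | $T_3$ |
|---|---|---|---|
| 6 | $\mathbb C^5$ | $(\mathbb C^5)^*$ | $\mathbb C$ |
| 7 | $\mathbb C^{10}$ | a half-spin module | the other half-spin module |
| 8 | $\Lambda^2\mathbb C^6$ | $\mathfrak{sl}_6$ | $\mathrm{Sym}^2\mathbb C^6$ |

The ring $A$ is Cohen–Macaulay, and it is Koszul [IM]. For any Koszul algebra, the product $\mu:T_1\otimes T_2\to T_3$ is surjective [BDGMS, Theorem 3.1]. In each case $T_3$ occurs once in $T_1\otimes T_2$, so equivariance determines $\mu$ up to a nonzero scalar.

**Claim.** *Let $\alpha_i\in\mathrm{GL}(T_i)$ satisfy $\mu(\alpha_1x,\alpha_2s)=\alpha_3\mu(x,s)$. Then there is $\gamma\in G$ such that $\alpha_1$ and $\alpha_2$ are scalar multiples of the actions of $\gamma$ on $T_1$ and $T_2$.*

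*Case $g=6$.* Here $\mu$ is a perfect pairing. Using $G$ and scalars, we arrange $\alpha_1=1$. Then $\alpha_2$ is scalar.

*Case $g=7$.* Here $\mu$ is Clifford multiplication, and $\mu(x,-)$ is invertible exactly when $x$ is not isotropic. So after rescaling, $\alpha_1$ is orthogonal. Considering $\mu(x,-)^{-1}\mu(y,-)$, we obtain the following identity of operators on $T_2$:
$$\alpha_2\,(xy)\,\alpha_2^{-1}=\alpha_1(x)\,\alpha_1(y).$$
The Clifford product of an orthonormal basis acts on $T_2$ as a nonzero scalar, so this identity forces $\det\alpha_1=1$. Using $G$, we arrange $\alpha_1=1$. Then $\alpha_2$ commutes with the even Clifford algebra and is scalar.

*Case $g=8$.* Put $E=\mathbb C^6$. Here $\mu(x\wedge y,X)=Xx\cdot y-x\cdot Xy$. The image of $\mu(\beta,-)$ is $L_\beta\cdot E$, where $L_\beta\subset E$ is the support of the bivector $\beta$. This image has dimension $11$, $18$ or $21$ according as $\beta$ has rank $2$, $4$ or $6$. Thus $\alpha_1$ preserves $\mathrm{Gr}(2,6)$, whose automorphism group is $\mathrm{PGL}_6$, and we may arrange $\alpha_1=1$.

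Now $\alpha_3$ preserves $L\cdot E$ for every $2$-plane $L$. It therefore preserves $x\cdot E=\bigcap_{L\ni x}L\cdot E$, and also the line $\mathbb C\,xy=x\cdot E\cap y\cdot E$ for independent $x,y$. These products form an irreducible spanning set of eigenvectors, so $\alpha_3$ is a scalar $c$. Then $\mu(-,\alpha_2X-cX)=0$ for all $X$. Since $T_2$ is irreducible and $\mu\ne0$, we get $\alpha_2=c$. This proves the claim.

The space $T_1$ consists of the quadrics through $\Sigma$, and $T_2\subset V^*\otimes T_1$ consists of their linear syzygies. Evaluating the linear coefficients of a syzygy gives a nonzero $\widetilde G$-equivariant map
$$\rho:V\to\mathrm{Hom}(T_2,T_1).$$
It is injective because $V$ is irreducible.

The linear equations of $U$ form a regular sequence on $A$. The quotient $A_U$ is Cohen–Macaulay of positive dimension, so it is the homogeneous coordinate ring of $\Sigma_U$. The minimal resolution of $A$ restricts to that of $A_U$. Hence restriction is an isomorphism of bigraded algebras
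$$T\cong\mathrm{Tor}^{\mathrm{Sym}\,U^*}(A_U,\mathbb C).$$
The same holds for $U'$. So $\phi$ induces an automorphism $\alpha$ of $T$. Transporting quadrics and syzygies along $\phi$ shows that
$$\rho(\phi u)=\alpha_1\,\rho(u)\,\alpha_2^{-1}\qquad(u\in U).$$
By the claim, the right side equals $\rho(c\gamma u)$ for some $c\in\mathbb C^*$ and $\gamma\in G$. Thus $\phi=c\gamma|_U$.

For uniqueness, an element of $\widetilde G$ that fixes $U$ pointwise acts trivially on $T$, by the restriction isomorphism. It then acts trivially on $V$, since $\rho$ is injective. ∎

## 6. Proof of Theorem B for $g=6,7,8$

### Step 1. The fibration over clusters

Shrink $\mathcal H_g$ so that its curves have no nontrivial automorphisms, isomorphic curves lie in the same $G$-orbit, and every odd theta characteristic gives a cluster. Let
$$\mathcal I=\mathcal H_g\times_{\mathcal M_g}\mathcal S_g^- .$$
This is the variety of pairs $(C,Z)$, where $C\in\mathcal H_g$ and $Z$ is a hyperplane section of $C$ that is a cluster. It is finite étale over $\mathcal H_g$. Its nonempty fibres over $\mathcal S_g^-$ are orbits of the connected group $G$. Hence $\mathcal I$ is irreducible and $\mathcal I/G\sim\mathcal S_g^-$.

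Let $\mathcal Z$ be the variety of clusters $Z\subset\Sigma$ that occur. Write $\mathbb P(U_Z)$ for the span of $Z$. Let $\mathcal Q$ be the vector bundle on $\mathcal Z$ with fibre $V/U_Z$. Its rank is
$$r=5,\ 10,\ 8\qquad\text{for}\qquad g=6,\ 7,\ 8 .$$
In each case $r\ge n$.

For $g=7,8$ we have $Z=\Sigma_{U_Z}$. The condition that $W\supset U_Z$ lie in $\mathcal H_g$ is open and nonempty. So $\mathcal I$ is birational to $\mathbb P(\mathcal Q)$ over $\mathcal Z$.

For $g=6$, put $U=U_Z$. The cluster $Z$ is cut on the curve $\Sigma_U$ by a nonzerodivisor $q\in(A_U)_2$, which is unique up to a scalar. For $W\supset U$ of dimension $6$, the surjection $(A_W)_2\to(A_U)_2$ has a $6$-dimensional kernel. The quadric sections of $\Sigma_W$ that meet $\mathbb P(U)$ in $Z$ therefore form an affine space of dimension $6$. So $\mathcal I$ is birational to an equivariant affine bundle of rank $6$ over $\mathbb P(\mathcal Q)$.

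The fibres of $\mathcal I\to\mathcal Z$ thus have dimension $10,9,7$ for $g=6,7,8$. Hence $\dim\mathcal Z-\dim G$ equals $5,9,14$, which is $\binom n2-n$ in each case. Equivalently,
$$\dim\mathcal Z+n=\dim\widetilde G+\dim P.\tag{6}$$

### Step 2. Isomorphisms of clusters

*For $Z,Z'\in\mathcal Z$, every linear isomorphism $U_Z\to U_{Z'}$ carrying $Z$ to $Z'$ extends to a unique element of $\widetilde G$.*

For $g=7,8$ this is Proposition 4. For $g=6$ it follows from Proposition 4 once we show that $Z\subset\mathbb P(U)$ determines $\Sigma_U$.

The ideal of $Z$ is generated by $q$ and the five Pfaffians defining $\Sigma_U$. No linear syzygy involves $q$, because $q$ is a nonzerodivisor in $A_U$. A basis of the linear syzygies is therefore given by the five columns of the skew matrix defining the Pfaffians. These columns are linearly independent over $\mathbb C$, so by skew-symmetry the rows are too. Hence the Pfaffians span the smallest space of quadrics $J$ such that all linear syzygies of $Z$ lie in $U^*\otimes J$. This recovers $\Sigma_U$ from $Z$.

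### Step 3. Passing to skew matrices

Let
$$\mathcal F=\{(\iota,[a]) : \iota:\mathbb C^n\hookrightarrow V\text{ linear},\ [a]\in P,\ \iota(Z_a)\in\mathcal Z\}.$$
The group $\widetilde G\times N$ acts by $(\gamma,\nu)(\iota,[a])=(\gamma\iota\nu^{-1},[\nu a\nu^t])$.

By Lemma 2(1), the map $\mathcal F\to\mathcal Z$ is surjective. The group $N$ acts freely on its fibres. So every $N$-invariant subvariety of $\mathcal F$ that dominates $\mathcal Z$ has dimension at least $\dim\mathcal Z+n$. By Step 2, every nonempty fibre of $\mathcal F\to P$ is a single free $\widetilde G$-orbit.

Now (6) shows that $\mathcal F\to P$ is dominant. It also shows that the preimage of a proper closed invariant subset of $P$ cannot dominate $\mathcal Z$. In particular, Lemma 2(2) applies to the general cluster. After shrinking, we obtain
$$\mathcal Z\longleftarrow\mathcal F\longrightarrow P,$$
where the left map is a principal $N$-bundle and the right map is a principal $\widetilde G$-bundle.

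The pullback of $\mathcal Q$ to $\mathcal F$ descends along the right map to an $N$-linearized vector bundle $\mathcal T$ of rank $r$. For a scalar $\lambda$, the element $(\lambda,\lambda)\in\widetilde G\times N$ acts trivially on $\mathcal F$ and by $\lambda$ on the pullback of $\mathcal Q$. So the scalars of $N$ act on $\mathcal T$ with weight one. Taking the two quotients in either order gives
$$\mathbb P(\mathcal Q)/G\sim\mathbb P(\mathcal T)/N .$$
This variety is rational by Lemma 3(2), which proves Theorem B for $g=7,8$.

For $g=6$, the same two principal bundles and Lemma 3(1) show that $\widetilde G/\mathbb G_m$ acts generically freely on $\mathcal Z$, and hence on $\mathbb P(\mathcal Q)$. By Step 1 and the no-name lemma,
$$\mathcal S_6^-\sim\mathbb P(\mathcal Q)/G\times\mathbb A^6,$$
which is rational. ∎

## 7. Proof of Theorem B for $g=5$

Here $n=4$. Use coordinates $(x,t)\in\mathbb C^4\oplus\mathbb C$ on $\mathbb P^4$. Consider pairs $(C,[a])$, where $C\subset\mathbb P^4$ is a canonical curve of general moduli with $C\cap\{t=0\}=Z_a$. The $8$-dimensional group $K=\mathbb C^4\rtimes N$ acts freely on these pairs by $(x,t)\mapsto(\nu x+tu,\,t)$. By Lemma 2(1), the pairs dominate $\mathcal S_5^-$. Any $K$-invariant subfamily that dominates $\mathcal S_5^-$ has dimension at least $12+8=20$.

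The curve $C$ is a complete intersection of three quadrics. So $Z_a$ is cut out by a $3$-dimensional space $J_a$ of quadrics, and $C$ has equations
$$q+t\,\varphi(q)+t^2\psi(q)=0\qquad(q\in J_a)$$
for unique linear maps $\varphi:J_a\to(\mathbb C^4)^*$ and $\psi:J_a\to\mathbb C$.

The nonempty fibres over $P$ are thus open in vector spaces of dimension $15$. Since $\dim P=5$, a general spin curve gives a general $[a]$. By Lemma 2(2), $\mathcal S_5^-\sim\mathcal X/K$, where $\mathcal X$ is the rank $15$ bundle of pairs $(\varphi,\psi)$ over an open subset of $P$.

The substitution $x\mapsto x+tu$ acts by
$$\varphi(q)\mapsto\varphi(q)+\partial_uq,\qquad\psi(q)\mapsto\psi(q)+\varphi(q)(u)+q(u).$$
The map $u\mapsto\partial_u|_{J_a}$ is injective, since $Z_a$ is not a cone. Hence $\mathcal X/\mathbb C^4$ is an $N$-equivariant affine bundle of rank $3$ over the rank $8$ vector bundle $\mathcal T$ with fibres
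$$\mathcal T_a=\mathrm{Hom}(J_a,(\mathbb C^4)^*)/\mathbb C^4 .$$
Pull these bundles back to $\Lambda^2\mathbb C^4$. We now divide by $\mathbb G_m\times N$, where the new factor rescales $a$.

Near $[e_i]$, choose affine-linear coordinates $z_1,z_2,w$ in which the line $e_i+wa_i$ is the $w$-axis. The local ideal of $Z_a$ is $I=(z_1,z_2,w^2)$, and $J_a$ maps isomorphically onto $I/\mathfrak mI$. So there is a unique $q_i\in J_a$ that is singular at $[e_i]$ and satisfies $q_i(a_i)=1$. Put
$$y_i=\varphi(q_i)(e_i)\qquad(i=1,\dots,4).$$
These linear forms descend to $\mathcal T_a$, because $(\partial_uq_i)(e_i)=0$. They are independent, because the tensors $q_i\otimes e_i$ are. Thus $(a,\varphi)\mapsto(a,y)$ makes $\mathcal T$ an affine bundle of rank $4$ over an open subset of $\Lambda^2\mathbb C^4\times\mathbb C^4$.

Permutation matrices permute the $y_i$. An element $(\lambda,s)$ with $s=\mathrm{diag}(s_i)$ replaces $a_i$ by $\lambda s_i\,s(a_i)$, and hence $q_i$ by $(\lambda s_i)^{-2}q_i\circ s^{-1}$. It therefore acts by
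$$a_{ij}\mapsto\lambda s_is_j\,a_{ij},\qquad y_i\mapsto\lambda^{-2}s_i^{-3}\,y_i .$$

The point $y=(1,1,1,1)$ has dense orbit, and its stabilizer is a product $\mathbb G_m\times F'$. The first factor is $\{(c^{-3},c^2\,\mathrm{Id})\}$, which acts on $a$ by multiplication by $c$. The second is the reflection group $F'=G(3,3,4)$ of monomial matrices whose nonzero entries are cube roots of unity with product $1$.

The group $F'$ contains no nontrivial scalar, so it acts faithfully on $\mathbb P(\Lambda^2\mathbb C^4)$. Consequently $\mathbb G_m\times N$ acts generically freely on the pairs $(a,y)$. The no-name and slice lemmas give
$$\mathcal S_5^-\sim\mathbb P(\Lambda^2\mathbb C^4)/F'\times\mathbb A^{7}.$$
Since $F'$ is a reflection group, $\mathbb C^4/F'\cong\mathbb A^4$. Lemma 1 now shows that $\mathcal S_5^-$ is rational. ∎
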